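\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cL{{\mathcal L}}
\def\fd{{\mathfrak d}}
\def\fe{{\mathfrak e}}
\def\fB{{\mathfrak B}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{A sum-product estimate beyond $4/3$ in prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $A\subseteq\F_p$ with $|A|\le p^{1/9}$ satisfies
\begin{align*}
\max\{|A+A|,|AA|\}&\gtrsim |A|^{145/108},\\
\max\{|A-A|,|AA|\}&\gtrsim |A|^{109/81}.
\end{align*}
For such sets this improves the exponent $39/32$ of Chen, Kerr and Mohammadi and the recent exponent $49/38$ of Lewko. The main new ingredient is the bound $E_3^+(A')\lesssim|A\pm A||AA|^{3/2}$ for a large subset $A'\subseteq A$. We obtain it by applying the Szemer\'edi--Trotter theorem in $\F_p^2$ both to sum sets and to the Fourier transforms of a dual pair of majorants.
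\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime. For $A\subseteq\F_p$ we write
$$A\pm A=\{a\pm b: a,b\in A\},\qquad AA=\{ab:a,b\in A\}.$$
Erd\H{o}s and Szemer\'edi~\cite{ES} asked how small the sum set and product set of a set of integers can be at the same time. In $\F_p$, Bourgain, Katz and Tao~\cite{BKT} showed that one of the two has size at least $|A|^{1+\delta}$, provided $p^{\varepsilon}<|A|<p^{1-\varepsilon}$. We are concerned with the value of $\delta$ for sets which are small compared with $p$. By a construction of Bloom, Sawin, Schildkraut and Zhelezov~\cite{BSSZ}, it stays bounded away from $1$ even for such sets.

Over $\R$, Elekes~\cite{El} derived the exponent $5/4$ from the Szemer\'edi--Trotter theorem. Solymosi~\cite{So} used the order of the reals to prove
\begin{equation}\label{eq:sol}
|A+A|^2|AA|\gtrsim|A|^4,
\end{equation}
which gives $4/3$. Konyagin and Shkredov~\cite{KS} were the first to pass this value, and Jia and Shen~\cite{JS} have recently reached $1.338794$.

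In prime fields, progress has followed that of incidence geometry. Roche-Newton, Rudnev and Shkredov~\cite{RNRS} obtained the exponent $6/5$. Building on work of Shakan and Shkredov, Chen, Kerr and Mohammadi~\cite[Theorem~1]{CKM} proved that
$$\max\{|A\pm A|,|AA|\}\gtrsim|A|^{39/32}\quad\text{for }|A|\le p^{64/117}.$$
For smaller sets the exponent was raised to $11/9$ by Rudnev, Shakan and Shkredov~\cite{RSS} and to $5/4$ by Mohammadi and Stevens~\cite{MS}. Lewko~\cite{Le} and, independently, Miao and Xie~\cite{MX} have now proved the Szemer\'edi--Trotter theorem in $\F_p^2$. From it Lewko deduced the exponent $52/41-\varepsilon$ for $|A|\le p^{41/71}$ and
$$\max\{|A+A|,|AA|\}\gg_\varepsilon|A|^{49/38-\varepsilon}\quad\text{for }|A|\le p^{1/3}.$$

Here we obtain exponents larger than $4/3$. The general plan is that of Konyagin and Shkredov: if \eqref{eq:sol} is nearly an equality, then the sets $A\cap\lambda^{-1}A$ have small multiplicative energy, and this leads to a contradiction. We need a substitute for the order of the reals. It is provided by Lemma~\ref{lem:free}, which shows that on a large subset of $A$ the map
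$$(a,b,c,d)\mapsto(a+c,\ b+d,\ b/a)$$
has almost no collisions. Its proof applies the incidence bound to dense sets of frequencies. (Incidence bounds have been used on sets of large Fourier coefficients before, for example by Shkredov~\cite{Shk}.) In Lemma~\ref{lem:E3} we deduce that some large $A'\subseteq A$ satisfies
$$E_3^+(A')\lesssim|A\pm A||AA|^{3/2}.$$
When $|A\pm A|$ and $|AA|$ are both about $|A|^{4/3}$ this bound is $|A|^{10/3}$, the least value permitted by the Cauchy--Schwarz inequality. The usual incidence argument gives only $|A|^{11/3}$. The rest of the proof adapts the higher energy method of Schoen and Shkredov~\cite{SS}, Rudnev and Stevens~\cite{RS} and Bloom~\cite{Bl}, together with a decomposition of Shakan~\cite{Sha}.

\subsection*{Asymptotic notation}
We write $X\ll Y$ or $Y\gg X$ if $X\le CY$ for an absolute constant $C$. We write $X\lesssim Y$ or $Y\gtrsim X$ if $X\ll(\log 2n)^CY$, where $n$ is the size of the set $A$ under discussion, or the stated upper bound for that size. No factor $\log p$ is hidden in this notation.

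\section{Main results}

We begin with the sum set. Note that $145/108=4/3+1/108=1.34259\ldots$

\begin{theorem}\label{thm:sum}
If $A\subseteq\F_p$ and $|A|\le p^{1/9}$, then
$$\max\{|A+A|,|AA|\}\gtrsim|A|^{145/108}.$$
\end{theorem}

For the difference set the argument gives the larger exponent $109/81=4/3+1/81=1.34567\ldots$

\begin{theorem}\label{thm:diff}
If $A\subseteq\F_p$ and $|A|\le p^{1/9}$, then
$$\max\{|A-A|,|AA|\}\gtrsim|A|^{109/81}.$$
\end{theorem}

Our range for $|A|$ is shorter than those in~\cite{CKM} and~\cite{Le}. The exponent $1/9$ comes from Lemma~\ref{lem:free}, and we have not been able to extend the theorems to $|A|\le p^{1/2}$. There is no reason to expect either exponent to be sharp.

\begin{remark}
Let $A\subseteq\C$ be finite. By Vu, Wood and Wood~\cite[Theorem~1.1]{VWW}, for infinitely many $p$ there is a ring homomorphism $\Z[A]\to\F_p$ which is injective on $A$. Hence both theorems hold for all finite sets of complex numbers. For real sets the exponent is larger than that of~\cite{JS}.
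\end{remark}

\section{Preliminaries}

Let $A,B,D$ be nonempty subsets of a finite abelian group. We denote by $r_{A\pm B}(x)$ the number of $(a,b)\in A\times B$ with $a\pm b=x$, and set
$$E_k(A)=\sum_xr_{A-A}(x)^k,\qquad E(A,B)=\sum_xr_{A-A}(x)r_{B-B}(x).$$
Thus $E(A,B)=\sum_xr_{A\pm B}(x)^2$ for either sign. Put
$$T(A,B,D)=\sum_{a\in A}r_{D-B}(a)=|\{(a,b)\in A\times B:a+b\in D\}|$$
and
$$\fd(A)=\max_{B,D}\frac{T(A,B,D)^3}{|B|^2|D|^2},\qquad
\fe(A)=\max_{B,D}\frac{T(A,B,D)^2}{|B|^{3/2}|D|}.$$
Up to normalisation and logarithms, $\fd(A)$ is the control of $A$ in the sense of~\cite{Bl}. Each of $E_k(A),\fd(A),\fe(A)$ is increasing in $A$. Superscripts $+$ and $\times$ indicate that the group is $\F_p$ or $\F_p^*$ respectively. For $A\subseteq\F_p^*$ and $\lambda\in\F_p^*$ let
$$A_\lambda=\{a\in A:\lambda a\in A\}.$$

Norms of functions on the group are taken with counting measure. Choosing for $D$ the dyadic level sets of $r_{A+B}$ or $r_{A-B}$, we find that for every $B$
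\begin{equation}\label{eq:norms}
\|r_{B\pm A}\|_3^3\lesssim\fd(A)|B|^2,\qquad\|r_{B\pm A}\|_2^2\lesssim\fe(A)|B|^{3/2}.
\end{equation}
For $F:\F_p\to\R$ we write $\widehat F(\xi)=\sum_xF(x)e^{-2\pi i\xi x/p}$. Norms of Fourier transforms are taken with the uniform probability measure, so that $\|F\|_2=\|\widehat F\|_2$ and, by the Hausdorff--Young inequality, $\|F\|_3\le\|\widehat F\|_{3/2}$.

The only deep result we use is the following theorem of Lewko~\cite[Theorem~1]{Le}; see also~\cite{MX}.

\begin{lemma}\label{lem:ST}
The number of incidences between $m$ points and $k$ lines in $\F_p^2$ is at most
$$3(mk)^{2/3}+m+k+mk/p.$$
\end{lemma}

It follows that, for a set of $m$ points and $j\ge4\max\{1,m/p\}$, the number of lines containing at least $j$ of the points is
\begin{equation}\label{eq:rich}
O(m^2/j^3+m/j).
\end{equation}
There are at most $m^2$ lines containing two or three of the points. Summing over dyadic $j$ gives the next statement.

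\begin{cor}\label{cor:cube}
Let $\Pi\subseteq\F_p^2$ have $m\le p$ points, and let $\cL$ be a set of lines, each containing between $2$ and $2m^{1/2}$ points of $\Pi$. Then
$$\sum_{\ell\in\cL}|\Pi\cap\ell|^3\ll m^2\log 2m.$$
\end{cor}

A line with slope in $\F_p^*$ meets a product set $U\times V$ in at most $(|U||V|)^{1/2}$ points. So for such lines and sets the upper restriction in Corollary~\ref{cor:cube} is automatic.

For a nonnegative function $h$ on $\F_p$ define
$$\|h\|_\times=\Big(\sum_{\lambda\ne0}\Big(\sum_{x\ne0}h(x)h(\lambda x)\Big)^2\Big)^{1/4}.$$
This is increasing in $h$. It is subadditive, being the $L^4$ norm of $\sum_{x\ne0}h(x)\chi(x)$ over multiplicative characters $\chi$. For $Z\subseteq\F_p^*$ we have $\|1_Z\|_\times^4=E_2^\times(Z)\le|Z|^3$. Over $\R$ the next bound is due to Roche-Newton and Rudnev~\cite{RNR}; we follow the proof in~\cite[Lemma~5]{JS}.

\begin{lemma}\label{lem:trap}
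If $B,D\subseteq\F_p$ are nonempty and $m=|B||D|\le p/2$, then
$$\|r_{D-B}\|_\times^4\ll m^3\log2m.$$
\end{lemma}

\begin{proof}
Let $\Pi=(D\times B)\cup(B\times D)$ and $k_\ell=|\Pi\cap\ell|$. If $\lambda(d-b)=d'-b'\ne0$, then $(d,b')$ and $(b,d')$ are distinct points of $\Pi$ on a line of slope $-\lambda$. Summing over the lines of this slope with $k_\ell\ge2$, we get
$$\Big(\sum_{x\ne0}r_{D-B}(x)r_{D-B}(\lambda x)\Big)^2\le\Big(\sum_\ell k_\ell^2\Big)^2\le2m\sum_\ell k_\ell^3.$$
Now sum over $\lambda$ and apply Corollary~\ref{cor:cube}.
\end{proof}

We next apply Lemma~\ref{lem:ST} to Fourier transforms. For $F:\F_p\to\R$ and $\lambda\in\F_p^*$ let
$$F_{[\lambda]}(x)=F(x)F(\lambda x)\quad(x\ne0),\qquad F_{[\lambda]}(0)=0.$$

\begin{lemma}\label{lem:dual}
Suppose $\|\widehat F\|_{3/2}\le1$ and $\|\widehat F\|_\infty\le M$, where $M\ge1$. Then for every $\Lambda\subseteq\F_p^*$
$$\sum_{\lambda\in\Lambda}\big\|\widehat{F_{[\lambda]}}\big\|_3^3\ll(\log2M)^8+\frac{|\Lambda|M^3}{p^2}.$$
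\end{lemma}

\begin{proof}
For functions $\varphi,\psi$ on $\F_p$ put
$$S_\lambda(\varphi,\psi)(\zeta)=\frac1p\sum_{\xi+\lambda\xi'=\zeta}\varphi(\xi)\psi(\xi')-\frac1{p^2}\sum_{\xi,\xi'}\varphi(\xi)\psi(\xi').$$
By Fourier inversion, $\widehat{F_{[\lambda]}}=S_\lambda(\widehat F,\widehat F)$.

First let $U,V\subseteq\F_p$ be nonempty, and put $m=|U||V|$ and $\sigma=m/p^2$. Let $k_\ell$ be the number of points of $U\times V$ on the line $\ell$. We estimate $\sum|k_\ell-m/p|^3$ over the lines $\xi+\lambda\xi'=\zeta$ with $\lambda\in\Lambda$ and $\zeta\in\F_p$. Put $j_0=4\max\{1,m/p\}$.

Since $k_\ell\le m^{1/2}$, the bound \eqref{eq:rich} shows that the lines with $k_\ell\ge j_0$ contribute $O(m^2)$ for each of $O(\log(2/\sigma))$ dyadic ranges. If $m\ge p$, the other lines contribute $O(m^2)$, because counting pairs of points gives
$$\sum_\ell(k_\ell-m/p)^2=pm-m^2/p,$$
the sum being over all lines of the plane. If $m<p$, the other lines have $|k_\ell-m/p|\le3$, and so contribute $O(|\Lambda|m)$. Dividing by $p^4$, we obtain
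\begin{equation}\label{eq:indicators}
\sum_{\lambda\in\Lambda}\|S_\lambda(1_U,1_V)\|_3^3\ll\sigma^2\log(2/\sigma)+|\Lambda|\sigma/p^2.
\end{equation}

Now split $\widehat F$ into the positive and negative parts of its real and imaginary parts. Each of these is of the form $\int_0^M1_{U_t}\,dt$, where $U_t$ has density at most $\sigma_t=\min\{1,t^{-3/2}\}$. By bilinearity, Minkowski's inequality and \eqref{eq:indicators}, the cube root of the sum in the lemma is
$$\ll\Big(\int_0^M\sigma_t^{2/3}\log^{1/3}(2/\sigma_t)\,dt\Big)^2+\Big(\frac{|\Lambda|}{p^2}\Big)^{1/3}\Big(\int_0^M\sigma_t^{1/3}\,dt\Big)^2.$$
The two integrals are $O((\log2M)^{4/3})$ and $O(M^{1/2})$ respectively.
\end{proof}

The following is our main tool. The extremal problem in its proof is a variant of the one behind Lozanovskii's factorisation theorem~\cite{Lo}.

\begin{lemma}\label{lem:free}
Let $A\subseteq\F_p^*$ have $n$ elements. Suppose $2n\le L\le2n^2$ and $L^{13}\le p^2$. Then there is $B\subseteq A$ with $|B|\gtrsim n$ such that, for every $\Lambda\subseteq\F_p^*$ with $|\Lambda|\le L$,
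$$\sum_{\lambda\in\Lambda}\sum_xr_{B_\lambda-B_\lambda}(x)\,r_{B-B}(x)\,r_{B-B}(\lambda x)\lesssim n^4.$$
\end{lemma}

\begin{proof}
Put $c=L^{-2}$, so that $c\le1/(4n^2)$. Among the functions $G:\F_p\to[0,\infty)$ which are positive on $A$, choose one minimising
$$\frac13\|\widehat G\|_3^3+c\sum_xG(x)-\frac1n\sum_{a\in A}\log G(a).$$
The minimum exists, since this expression tends to infinity if some $G(x)\to\infty$ or some $G(a)\to0$ with $a\in A$. Define the real function $f$ by $\widehat f=\widehat G|\widehat G|$. The derivative of the first term with respect to $G(x)$ is $f(x)$. Hence $f\ge-c$ everywhere, $f(x)=-c$ if $x\notin A$ and $G(x)>0$, and
\begin{equation}\label{eq:kkt}
f(a)+c=\frac1{nG(a)}\qquad(a\in A).
\end{equation}
Multiplying $f+c$ by $G$ and summing gives
$$\|\widehat G\|_3^3+c\sum_xG(x)=1.$$
Let $g(x)=\sum_yG(x+y)G(y)$. This function is even and nonnegative, and $\widehat g=|\widehat G|^2=|\widehat f|$. Therefore
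\begin{equation}\label{eq:fg}
\|\widehat f\|_{3/2}=\|\widehat g\|_{3/2}\le1,\qquad\|\widehat f\|_\infty=\|\widehat g\|_\infty\le L^4.
\end{equation}
In particular $\|f\|_3,\|g\|_3\le1$. Thus $|f|\le1$ and $G(x)^2\le g(0)\le1$ for all $x$.

By \eqref{eq:kkt}, every $a\in A$ satisfies
$$\frac1{2n}\le G(a)\le1,\qquad f(a)\ge\frac1{2nG(a)}\ge\frac1{2n}.$$
So there are $\gamma>0$ and $B\subseteq A$ with $|B|\gtrsim n$ such that $\gamma\le G<2\gamma$ on $B$. Then
\begin{equation}\label{eq:major}
f\ge\frac1{4n\gamma}\ \text{ on }B,\qquad g\ge\gamma^2r_{B-B}\ \text{ on }\F_p.
\end{equation}

For $\lambda\in\Lambda$ consider the symmetric bilinear form
$$\fB_\lambda(u,v)=\sum_{y,y'}u(y)v(y')g_{[\lambda]}(y-y').$$
Parseval's identity and H\"older's inequality give $|\fB_\lambda(u,u)|\le\|\widehat u\|_3^2\|\widehat{g_{[\lambda]}}\|_3$. We apply Lemma~\ref{lem:dual} to $f$ and to $g$ with $M=L^4$. Since $L^{13}\le p^2$, another use of H\"older's inequality yields
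\begin{equation}\label{eq:upper}
\sum_{\lambda\in\Lambda}|\fB_\lambda(f_{[\lambda]},f_{[\lambda]})|\lesssim1.
\end{equation}

It remains to show that the negative values of $f$ do no harm. Fix $\lambda$ and write $u=f_{[\lambda]}=u_1+u_2$, where $u_1=u\,1_{\{u\ge c\}}$. Let $u_-=\max\{-u,0\}$. As $-c\le f\le1$, we have $|u_2|\le c$ and $u_-(x)\le c(|f(x)|+|f(\lambda x)|)$. Also $\|u\|_{3/2}\le\|f\|_3^2\le1$, and likewise $\|g_{[\lambda]}\|_{3/2}\le1$. Hence
$$\|u_1\|_1\le c^{-1/2},\qquad\|u_2\|_2^2\le c^{1/2},\qquad\|u_-\|_3\le2c.$$
Since $u_1$ and $g_{[\lambda]}$ are nonnegative,
$$\fB_\lambda(u_1,u_2)\ge-\fB_\lambda(u_1,u_-)\ge-\|u_1\|_1\|u_-\|_3\|g_{[\lambda]}\|_{3/2}\ge-2c^{1/2}.$$
Moreover
$$\fB_\lambda(u_2,u_2)+g(0)^2\|u_2\|_2^2=\sum_{s,t}\Big(\sum_yu_2(y)G(s-y)G(t-\lambda y)\Big)^2\ge0,$$
so $\fB_\lambda(u_2,u_2)\ge-c^{1/2}$. It follows that
\begin{equation}\label{eq:lower}
\fB_\lambda(u_1,u_1)\le\fB_\lambda(u,u)+5/L.
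\end{equation}

On $B_\lambda$ we have $u\ge1/(4n^2)\ge c$, and so $u_1=u$ there. By \eqref{eq:major},
$$\fB_\lambda(u_1,u_1)\ge\frac{\gamma^4}{(4n\gamma)^4}\sum_{x\ne0}r_{B_\lambda-B_\lambda}(x)r_{B-B}(x)r_{B-B}(\lambda x).$$
Together with \eqref{eq:upper} and \eqref{eq:lower}, this bounds the terms with $x\ne0$. Those with $x=0$ contribute $|B|^2\sum_\lambda|B_\lambda|\le n^4$.
\end{proof}

We will twice need a regularisation of the kind used in~\cite{RS}.

\begin{lemma}\label{lem:stable}
Let $|A|=n$, and let $\Phi$ assign a number in $[1,n^7]$ to each nonempty subset of $A$. Put $\eta=1/(14\log_2n+4)$. There is $A'\subseteq A$ with $|A'|\ge n/2$ such that $\Phi(A'')\ge\Phi(A')/2$ whenever $A''\subseteq A'$ and $|A'\setminus A''|\le\eta n$.
\end{lemma}

\begin{proof}
Start from $A$ and pass to a subset violating the conclusion for as long as one exists. Each step at least halves $\Phi$ and removes at most $\eta n$ elements. The process stops after at most $7\log_2n$ steps.
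\end{proof}

We can now prove the third moment estimate described in the introduction.

\begin{lemma}\label{lem:E3}
Let $A\subseteq\F_p^*$ be nonempty with $(2|AA|)^{13}\le p^2$, and let $X$ be either $A+A$ or $A-A$. There is $A'\subseteq A$ with $|A'|\gtrsim|A|$ and
$$E_3^+(A')\lesssim|X||AA|^{3/2}.$$
\end{lemma}

\begin{proof}
Let $n=|A|$. The hypothesis gives $n^4\le p$, so Corollary~\ref{cor:cube} applies to all product sets below. Take $B$ from Lemma~\ref{lem:free} with $L=2|AA|$, and then $A'\subseteq B$ from Lemma~\ref{lem:stable} with $\Phi=E_3^+$. Write $r=r_{A'-A'}$, $E=E_3^+(A')$ and
$$d(a)=\sum_{a'\in A'}r(a'-a)^2,\qquad Z=\{a\in A':d(a)\ge E/(4n)\}.$$
We have $E_3^+(A'\setminus Z)\le\sum_{a\in A'\setminus Z}d(a)\le E/4$. The choice of $A'$ therefore forces $|Z|\gtrsim n$.

Put $\tau_\lambda=|Z_\lambda|$, $\tau=|Z|^2/(2|AA|)$ and $\Lambda=\{\lambda:\tau_\lambda\ge\tau\}$. Since $\sum_\lambda\tau_\lambda=|Z|^2$ and $\sum_\lambda\tau_\lambda^2\ge|Z|^4/|AA|$,
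\begin{equation}\label{eq:Lambda}
|\Lambda|\le2|AA|,\qquad\sum_{\lambda\in\Lambda}\tau_\lambda^2\gtrsim n^4/|AA|.
\end{equation}
If $\tau<2$ then $|AA|\gtrsim n^2$, and the result follows from $E\le n^4$. So assume $\tau\ge2$.

Let $Q=A'\times A'$ and $P_\lambda=\{(z,\lambda z):z\in Z_\lambda\}$. Let $\cL$ be the set of lines which meet $Q$ and have slope in $\Lambda$. For $\ell\in\cL$ of slope $\lambda$ put
$$\tau_\ell=\tau_\lambda,\quad\mu_\ell=|Q\cap\ell|,\quad k_\ell=|(X\times X)\cap\ell|,\quad E_\ell=E(Q\cap\ell,P_\lambda),$$
the energy being taken in $\F_p^2$. With the sign used to define $X$, the set $(Q\cap\ell)\pm P_\lambda$ lies in $(X\times X)\cap\ell$. Thus $k_\ell\ge2$ and, by the Cauchy--Schwarz inequality, $(\tau_\ell\mu_\ell)^2\le k_\ell E_\ell$. Lemma~\ref{lem:free} gives
$$\sum_{\ell\in\cL}E_\ell=\sum_{\lambda\in\Lambda}\sum_xr_{Z_\lambda-Z_\lambda}(x)r(x)r(\lambda x)\lesssim n^4.$$
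By H\"older's inequality and Corollary~\ref{cor:cube},
\begin{equation}\label{eq:threehalves}
\sum_{\ell\in\cL}(\tau_\ell\mu_\ell)^{3/2}\le\Big(\sum_{\ell\in\cL}k_\ell^3\Big)^{1/4}\Big(\sum_{\ell\in\cL}E_\ell\Big)^{3/4}\lesssim|X|n^3.
\end{equation}
The integers $\mu_\ell$ sum to $|Q|\gtrsim n^2$ over the lines of any one slope. Hence \eqref{eq:threehalves} implies
\begin{equation}\label{eq:tau}
\sum_{\lambda\in\Lambda}\tau_\lambda^{3/2}\lesssim|X|n.
\end{equation}

We claim that, for all $U,V\subseteq A-A$,
\begin{equation}\label{eq:claim}
\sum_{\ell\in\cL}\tau_\ell\mu_\ell\,|(U\times V)\cap\ell|\lesssim\big(|X|n^3|U||V|\big)^{2/3}.
\end{equation}
For the lines containing at least two points of $U\times V$, this follows from H\"older's inequality, \eqref{eq:threehalves} and Corollary~\ref{cor:cube}. At most $|U||V|$ lines of each slope contain exactly one point. By H\"older's inequality, such lines contribute at most
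$$\Big(|U||V|\sum_{\lambda\in\Lambda}\tau_\lambda^{3/2}\Big)^{2/3}\Big(\sum_{\ell\in\cL}\mu_\ell^3\Big)^{1/3}.$$
Corollary~\ref{cor:cube} gives $\sum_{\ell\in\cL}\mu_\ell^3\lesssim n^4+|\Lambda|n^2\ll n^4$, so \eqref{eq:claim} follows from \eqref{eq:tau}.

Finally let $w(x,y)=r(x)^2r(y)^2$ and consider
$$W=\sum_{\lambda\in\Lambda}\tau_\lambda\sum_{q\in Q}\sum_{v\in P_\lambda}w(q-v)=\sum_{\lambda\in\Lambda}\tau_\lambda\sum_{z\in Z_\lambda}d(z)d(\lambda z).$$
By \eqref{eq:Lambda} and the definition of $Z$ we have $W\gtrsim n^2E^2/|AA|$. On the other hand, $q-P_\lambda$ lies on the line of slope $\lambda$ through $q$, so
$$W\le\sum_{\ell\in\cL}\tau_\ell\mu_\ell\sum_{v\in\ell}w(v).$$
Apply \eqref{eq:claim} to each pair of dyadic level sets of $r$. A level set $U$ of height $t$ has $t^2|U|^{2/3}\le E^{2/3}$, and therefore $W\lesssim|X|^{2/3}n^2E^{4/3}$. The two bounds for $W$ give $E^{2/3}\lesssim|X|^{2/3}|AA|$.
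\end{proof}

The next two lemmas hold in any finite abelian group. The first is the counting argument of~\cite{SS} and~\cite{RS}, based on the Katz--Koester inclusion~\cite{KK}, and estimated as in~\cite{Bl}. We keep the energy separate from the control, because Lemma~\ref{lem:E3} bounds only the former.

\begin{lemma}\label{lem:count}
Let $|A|=n$, let $X$ be either $A+A$ or $A-A$, and let $0<\eta\le1/2$. There is $A^\circ\subseteq A$ with $|A\setminus A^\circ|\le\eta n$ such that the following holds. For any set $R$, if
$$\sigma(R)=\sum_{z\in R}r_{A^\circ-A^\circ}(z),\qquad\Xi(R)=\sum_{z\in R}E(A,A\cap(A-z)),$$
then
\begin{align}
\eta n^4\sigma(R)^2&\lesssim\Xi(R)\,\fe(A)\,|R|^{3/4}|X|^{7/4},\label{eq:ce}\\
\eta n^4\sigma(R)^2&\lesssim\Xi(R)\,(n\fd(A))^{1/2}|R|^{5/6}|X|^{5/3}.\label{eq:cd}
\end{align}
Moreover $\Xi(R)\le E_3(A)$.
\end{lemma}

\begin{proof}
Write $X=A\pm A$ and let
$$P=\{y\in X:r_{A\pm A}(y)\ge\eta n^2/(2|X|)\}.$$
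At most $\eta n^2/2$ pairs $(b,a)\in A^2$ have $b\pm a\notin P$. Let $A^\circ$ consist of those $b\in A$ for which $b\pm a\in P$ for at least $n/2$ values of $a\in A$. Then $|A\setminus A^\circ|\le\eta n$.

There are at least $n\sigma(R)/2$ triples $(z,b,a)\in R\times A^\circ\times A$ with $b+z\in A^\circ$ and $b\pm a\in P$. Send each one to $(z,b\pm a)$. At most $\Xi(R)$ ordered pairs of triples have the same image. Every image $(z,y)$ has $y\in P$ and $y+z\in X$. By the definition of $P$, the number of images is at most
$$\frac{2|X|}{\eta n^2}\,|\{(z,b,a)\in R\times A^2:z+b\pm a\in X\}|=\frac{2|X|}{\eta n^2}\sum_xr_{R+A}(x)r_{X\mp A}(x).$$
The Cauchy--Schwarz inequality now gives
$$\eta n^4\sigma(R)^2\ll\Xi(R)|X|\sum_xr_{R+A}(x)r_{X\mp A}(x).$$
The last sum is at most each of
$$\|r_{R+A}\|_2\|r_{X\mp A}\|_2\quad\text{and}\quad\|r_{R+A}\|_1^{1/2}\|r_{R+A}\|_3^{1/2}\|r_{X\mp A}\|_3.$$
So \eqref{eq:ce} and \eqref{eq:cd} follow from \eqref{eq:norms}. For the final assertion, note that summing $r_{(A\cap(A-z))-(A\cap(A-z))}(x)$ over all $z$ gives $r_{A-A}(x)^2$.
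\end{proof}

\begin{lemma}\label{lem:struct}
Let $|A|=n$. If $|A-A|\le N$, then
\begin{equation}\label{eq:diff}
\fe(A)\gtrsim\frac{n^8}{N^{5/2}E_3(A)},\qquad\fd(A)\gtrsim\frac{n^{15}}{N^5E_3(A)^2}.
\end{equation}
If $|A+A|\le N$, then
\begin{equation}\label{eq:sum}
\fe(A)\gtrsim\frac{n^{11}}{N^{7/2}E_3(A)^{3/2}},\qquad\fd(A)\gtrsim\frac{n^{19}}{N^{19/3}E_3(A)^{8/3}},
\end{equation}
and there is a set $R$ with $|R|\lesssim N$ such that
\begin{equation}\label{eq:box}
\fd(A)^3\Big(\sum_{z\in R}E_2(A\cap(A-z))\Big)^2\gtrsim\frac{n^{25}}{N^{11}}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:diff}, apply Lemma~\ref{lem:count} with $\eta=1/2$ and $R=X=A-A$, so that $\sigma(R)\ge n^2/4$.

Now suppose $|A+A|\le N$. By monotonicity we may replace $A$ by the subset given by Lemma~\ref{lem:stable} for $\Phi=E_2E_3$. Write $E_k=E_k(A)$. Apply Lemma~\ref{lem:count} with $X=A+A$ and the value of $\eta$ from Lemma~\ref{lem:stable}. Then $E_k(A^\circ)\ge E_k/2$ for $k=2,3$. Choose dyadic level sets
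$$R_k=\{z:t_k\le r_{A^\circ-A^\circ}(z)<2t_k\}\quad\text{with}\quad t_k^k|R_k|\gtrsim E_k\qquad(k=2,3).$$

We have $\sigma(R_2)^2\gtrsim E_2|R_2|$ and
$$|R_2|=\frac{(t_2^2|R_2|)^3}{(t_2^3|R_2|)^2}\gtrsim\frac{E_2^3}{E_3^2}.$$
As $\Xi(R_2)\le E_3$, the bounds \eqref{eq:ce} and \eqref{eq:cd} give
\begin{equation}\label{eq:R2}
\fe(A)\gtrsim\frac{n^4E_2^{7/4}}{N^{7/4}E_3^{3/2}},\qquad\fd(A)\gtrsim\frac{n^7E_2^3}{N^{10/3}E_3^{8/3}}.
\end{equation}
Since $E_2\gg n^4/N$, this proves \eqref{eq:sum}.

For \eqref{eq:box} we take $R=R_3$. From $t_3|R|\le n^2$ and $t_3^3|R|\gtrsim E_3\ge E_2^2/n^2$ we get $t_3\gtrsim n^2/N$, and hence $|R|\lesssim N$. Let $U=\sum_{z\in R}E_2(A\cap(A-z))$. Two applications of the Cauchy--Schwarz inequality give $\Xi(R)\le(E_2|R|U)^{1/2}$. Inserting this into \eqref{eq:cd}, we obtain
$$\fd(A)\gtrsim\frac{n^7(t_3^3|R|)^{4/3}}{N^{10/3}E_2U}\gtrsim\frac{n^7E_3^{4/3}}{N^{10/3}E_2U}.$$
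Multiply the square of this bound by the second bound in \eqref{eq:R2}. The factors $E_3$ cancel, leaving $\fd(A)^3U^2\gtrsim n^{21}E_2/N^{10}\gg n^{25}/N^{11}$.
\end{proof}

It remains to convert lower bounds for $\fd^+$ and $\fe^+$ into multiplicative information. For this we use a greedy covering, as in~\cite{Sha}.

\begin{lemma}\label{lem:cover}
Let $A\subseteq\F_p$ with $|A|\le n$. Suppose that to each $A'\subseteq A$ with $|A'|\ge|A|/2$ we have assigned a triple $(B,D,T)$ with $T=T^+(A',B,D)>0$. Then there are $A^*\subseteq A$ with $|A^*|\ge|A|/2$, assigned triples $(B_i,D_i,T_i)$ and weights $w_i>0$ such that
$$1_{A^*}\le\sum_iw_ir_{D_i-B_i},\qquad\sum_iw_iT_i\lesssim n.$$
\end{lemma}

\begin{proof}
Given $A'$, list the values of $r_{D-B}$ on $A'$ as $v_1\ge v_2\ge\cdots$. Their sum is $T$, so $kv_k\ge T/(1+\log n)$ for some $k$. Remove the corresponding $k$ elements from $A'$ and use the weight $w=1/v_k$, for which $wT\le k(1+\log n)$. Start with $A'=A$ and repeat until fewer than $|A|/2$ elements remain. Let $A^*$ be the set of removed elements.
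\end{proof}

The following is a form of Shakan's decomposition~\cite{Sha}, which Lewko~\cite{Le} also used in positive characteristic.

\begin{lemma}\label{lem:shakan}
Let $A\subseteq\F_p^*$ with $|A|\le n\le p^{1/3}$. Suppose $\fd^+(A')\ge d_0>0$ for every $A'\subseteq A$ with $|A'|\ge|A|/2$. Then there is $A^*\subseteq A$ with $|A^*|\ge|A|/2$ and $\fd^\times(A^*)\lesssim n^3/d_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cover} to pairs $B,D$ attaining $\fd^+(A')$. Put $d_1=\fd^\times(A^*)$, and let $C,Y\subseteq\F_p^*$ attain it. We may assume $d_0d_1\ge n^3$.

Suppose that $T^3\ge d|B|^2|D|^2$ and $T\le\min\{n|B|,n|D|,|B||D|\}$. From $T^3\le(n|B|)(n|D|)^2$ and $T^2\le(n|B|)(|B||D|)$, and the same bounds with $B,D$ interchanged, we get
$$|B|,|D|\le\frac{n^3}{d},\qquad\frac{|D|}{|B|^2},\frac{|B|}{|D|^2}\le\frac{n^3}{d^2}.$$
This applies to $(B_i,D_i,d_0)$ and to $(C,Y,d_1)$. Hence $m=|D_i||Y|$ and $k=|B_i||C|$ satisfy $m\le n^3\le p$, $m\le k^2$ and $k\le m^2$.

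The sum $\sum_{c\in C,y\in Y}r_{D_i-B_i}(y/c)$ counts incidences between the $m$ points of $D_i\times Y$ and the $k$ distinct lines $y=c(x-b)$ with $b\in B_i$ and $c\in C$. By Lemma~\ref{lem:ST} it is
$$\ll(mk)^{2/3}\le T_id_0^{-1/3}(|C||Y|)^{2/3}.$$
Summing with the weights $w_i$ gives $T^\times(A^*,C,Y)\lesssim nd_0^{-1/3}(|C||Y|)^{2/3}$, which is the assertion.
\end{proof}

\begin{lemma}\label{lem:slices}
Let $A\subseteq\F_p^*$ with $|A|\le n\le(p/2)^{1/3}$. Suppose $\fe^+(A')\ge e_0\ge n^{5/4}$ for every $A'\subseteq A$ with $|A'|\ge|A|/2$. Then there is $A^*\subseteq A$ with $|A^*|\ge|A|/2$ such that, for every $R\subseteq\F_p^*$ with $|R|\le n^{3/2}$,
$$\sum_{\lambda\in R}E_2^\times(A^*_\lambda)\lesssim n^8/e_0^4.$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cover} to pairs $B,D$ attaining $\fe^+(A')$. Since $T^+(A',B,D)=T^+(A',-D,-B)$, maximality forces $|B_i|\le|D_i|$. We have $T_i^2\ge e_0|B_i|^{3/2}|D_i|$. Comparing this with $T_i\le n|B_i|$ gives
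$$|D_i|\le n^4/e_0^2\le n^{3/2}.$$
Comparing it with $T_i^2\le n|B_i|^2|D_i|$ gives $|B_i|^{1/2}\ge e_0/n$, so that $T_i^2\ge e_0|B_i|^{5/2}\ge e_0^2|B_i|^2/n$. Consequently
\begin{equation}\label{eq:weights}
\sum_iw_i|B_i|^{3/4}|D_i|^{1/2}\lesssim\frac n{e_0^{1/2}},\qquad\sum_iw_i|B_i|\lesssim\frac{n^{3/2}}{e_0}.
\end{equation}

For a line $\ell$ of slope $\lambda\in R$, let $B^{ij}_\ell$ and $D^{ij}_\ell$ be the sets of first coordinates of $(B_i\times B_j)\cap\ell$ and $(D_i\times D_j)\cap\ell$. Put $h^{ij}_\ell=r_{D^{ij}_\ell-B^{ij}_\ell}$. Summing over the lines of slope $\lambda$, we have
$$r_{D_i-B_i}(x)\,r_{D_j-B_j}(\lambda x)=\sum_\ell h^{ij}_\ell(x).$$
Hence $1_{A^*_\lambda}\le h'_\lambda+h''_\lambda$, where $h'_\lambda$ and $h''_\lambda$ are the parts of $\sum_{i,j,\ell}w_iw_jh^{ij}_\ell$ with $|D^{ij}_\ell|=1$ and $|D^{ij}_\ell|\ge2$ respectively.

By \eqref{eq:weights},
$$\|h'_\lambda\|_1\le\sum_{i,j}w_iw_j|B_i||B_j|\lesssim n^3/e_0^2.$$
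Thus $2h''_\lambda\ge1$ on $A^*_\lambda$, apart from an exceptional set of size $\lesssim n^3/e_0^2$. It follows that
\begin{equation}\label{eq:split}
E_2^\times(A^*_\lambda)\lesssim\|h''_\lambda\|_\times^4+n^9/e_0^6.
\end{equation}
By Lemma~\ref{lem:trap} and H\"older's inequality,
\begin{align*}
\|h''_\lambda\|_\times&\lesssim\sum_{i,j}w_iw_j\sum_\ell\big(|B^{ij}_\ell||D^{ij}_\ell|\big)^{3/4}\\
&\le\sum_{i,j}w_iw_j(|B_i||B_j|)^{3/4}\Big(\sum_\ell|D^{ij}_\ell|^3\Big)^{1/4},
\end{align*}
where $\ell$ runs over the lines of slope $\lambda$ with $|D^{ij}_\ell|\ge2$. Take the $\ell^4$ norm over $\lambda\in R$. Minkowski's inequality, Corollary~\ref{cor:cube} and \eqref{eq:weights} give
$$\Big(\sum_{\lambda\in R}\|h''_\lambda\|_\times^4\Big)^{1/4}\lesssim\sum_{i,j}w_iw_j(|B_i||B_j|)^{3/4}(|D_i||D_j|)^{1/2}\lesssim\frac{n^2}{e_0}.$$
The last term in \eqref{eq:split} contributes at most $n^{21/2}/e_0^6\le n^8/e_0^4$ in total.
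\end{proof}

\section{Proof of Theorem~\ref{thm:sum}}

We may assume that $0\notin A$ and that $n=|A|$ is large. Put $N=\max\{|A+A|,|AA|\}$. There is nothing to prove unless
\begin{equation}\label{eq:N}
N\le n^{145/108}.
\end{equation}
Then $(2N)^{13}\le n^{18}\le p^2$. By Lemma~\ref{lem:E3} there is $A_1\subseteq A$ with
$$|A_1|\gtrsim n,\qquad E_3^+(A_1)\lesssim N^{5/2}.$$

Let $e_0$ and $d_0$ be the least values of $\fe^+(A')$ and $\fd^+(A')$ over all $A'\subseteq A_1$ with $|A'|\ge|A_1|/4$. By \eqref{eq:sum},
\begin{equation}\label{eq:edsum}
e_0\gtrsim\frac{n^{11}}{N^{29/4}},\qquad d_0\gtrsim\frac{n^{19}}{N^{13}}.
\end{equation}
From \eqref{eq:N} we get $e_0\gtrsim n^{547/432}$, and so $e_0\ge n^{5/4}$.

Apply Lemma~\ref{lem:slices} to $A_1$, and then Lemma~\ref{lem:shakan} to the resulting subset. We obtain a set $C\subseteq A$ with $|C|\gtrsim n$ such that
$$\fd^\times(C)\lesssim\frac{n^3}{d_0},\qquad\sum_{\lambda\in R}E_2^\times(C_\lambda)\lesssim\frac{n^8}{e_0^4}\quad\text{whenever }|R|\le n^{3/2}.$$

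Since $|CC|\le N$, we may apply \eqref{eq:box} to $C$ in the group $\F_p^*$. The set $R$ which it provides has $|R|\lesssim N$, and hence $|R|\le n^{3/2}$. Therefore
$$\frac{n^{25}}{N^{11}}\lesssim\Big(\frac{n^3}{d_0}\Big)^3\Big(\frac{n^8}{e_0^4}\Big)^2,$$
that is,
\begin{equation}\label{eq:final}
d_0^3e_0^8\lesssim N^{11}.
\end{equation}
Inserting \eqref{eq:edsum}, we arrive at $n^{57+88}\lesssim N^{39+58+11}$. Thus $N^{108}\gtrsim n^{145}$, as required.

\section{Proof of Theorem~\ref{thm:diff}}

Again assume that $0\notin A$ and that $n=|A|$ is large. Put $N=\max\{|A-A|,|AA|\}$ and suppose $N\le n^{109/81}$. We still have $(2N)^{13}\le n^{18}\le p^2$. So Lemma~\ref{lem:E3}, with $X=A-A$, gives $A_1\subseteq A$ with $|A_1|\gtrsim n$ and $E_3^+(A_1)\lesssim N^{5/2}$.

Define $e_0$ and $d_0$ as in the previous section. This time \eqref{eq:diff} gives
$$e_0\gtrsim\frac{n^8}{N^5},\qquad d_0\gtrsim\frac{n^{15}}{N^{10}}.$$
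In particular $e_0\gtrsim n^{103/81}$, so $e_0\ge n^{5/4}$. The derivation of \eqref{eq:final} used only this inequality and the bound $|AA|\le N\le n^{1.35}$, and it applies without change. Hence $n^{45+64}\lesssim N^{30+40+11}$, that is, $N^{81}\gtrsim n^{109}$.

\begin{thebibliography}{99}

\bibitem{Bl} T. F. Bloom, \emph{Control and its applications in additive combinatorics}, arXiv:2501.09470.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{CKM} C. Chen, B. Kerr and A. Mohammadi, \emph{A new sum-product estimate in prime fields}, arXiv preprint, July 2018.

\bibitem{El} G. Elekes, \emph{On the number of sums and products}, Acta Arith. \textbf{81} (1997), 365--367.

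\bibitem{ES} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 213--218.

\bibitem{JS} X. Jia and J. Shen, \emph{Bounds for the real sum-product exponent}, arXiv:2612.49722.

\bibitem{KK} N. H. Katz and P. Koester, \emph{On additive doubling and energy}, SIAM J. Discrete Math. \textbf{24} (2010), 1684--1693.

\bibitem{KS} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, Proc. Steklov Inst. Math. \textbf{290} (2015), 288--299.

\bibitem{Le} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{Lo} G. Ya. Lozanovskii, \emph{On some Banach lattices}, Siberian Math. J. \textbf{10} (1969), 419--431.

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{MS} A. Mohammadi and S. Stevens, \emph{Attaining the exponent $5/4$ for the sum-product problem in finite fields}, Int. Math. Res. Not. (2023), 3516--3532.

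\bibitem{RNR} O. Roche-Newton and M. Rudnev, \emph{On the Minkowski distances and products of sum sets}, Israel J. Math. \textbf{209} (2015), 507--526.

\bibitem{RNRS} O. Roche-Newton, M. Rudnev and I. D. Shkredov, \emph{New sum-product type estimates over finite fields}, Adv. Math. \textbf{293} (2016), 589--605.

\bibitem{RSS} M. Rudnev, G. Shakan and I. D. Shkredov, \emph{Stronger sum-product inequalities for small sets}, arXiv:1808.08465.

\bibitem{RS} M. Rudnev and S. Stevens, \emph{An update on the sum-product problem}, Math. Proc. Cambridge Philos. Soc. \textbf{173} (2022), 411--430.

\bibitem{SS} T. Schoen and I. D. Shkredov, \emph{On sumsets of convex sets}, Combin. Probab. Comput. \textbf{20} (2011), 793--798.

\bibitem{Sha} G. Shakan, \emph{On higher energy decompositions and the sum-product phenomenon}, Math. Proc. Cambridge Philos. Soc. \textbf{167} (2019), 599--617.

\bibitem{Shk} I. D. Shkredov, \emph{A short remark on the multiplicative energy of the spectrum}, Math. Notes \textbf{105} (2019).

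\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. \textbf{222} (2009), 402--408.

\bibitem{VWW} V. H. Vu, M. M. Wood and P. M. Wood, \emph{Mapping incidences}, J. London Math. Soc. \textbf{84} (2011), 433--445.

\end{thebibliography}

\end{document}
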